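\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Sbar}{{\overline{S}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\dR}{{\mathrm{dR}}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\End}{End}
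\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\defi}[1]{\textsf{#1}}
\numberwithin{equation}{section}

\title{Finiteness of Veech surfaces in one-parameter families of genus $2$ curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-isotrivial one-parameter family of genus $2$ translation surfaces over $\Qbar$, whose generic Jacobian has geometric endomorphism ring $\Z$, contains only finitely many Veech surfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1989, Veech found translation surfaces that do not cover a torus and yet have a lattice of affine symmetries \cite{Vee89}. A \defi{translation surface} is a pair $(X,\omega)$, where $X$ is a compact Riemann surface and $\omega\neq 0$ is a holomorphic $1$-form. The group $\GL_2^+(\R)$ acts on the moduli space of such pairs, and $(X,\omega)$ is a \defi{Veech surface} if its stabilizer is a lattice in $\SL_2(\R)$. Its orbit, taken up to scaling of the form, is then an algebraic curve, called a \defi{Teichm\"uller curve}. In genus $2$ the moduli space has two strata,
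\begin{displaymath}
\Omega\cM_2=\cH(2)\sqcup\cH(1,1),
\end{displaymath}
indexed by the orders of the zeros of $\omega$. Their Veech surfaces are classified (see \cite{GJ00}, \cite{McM03}, \cite{Cal04}, \cite{McM06}, \cite{McM07}). In $\cH(2)$ they are the eigenforms for real multiplication on $\Jac(X)$, square discriminants included, and they sweep out the Weierstrass curves $W_D$. In $\cH(1,1)$ they are the orbit of the regular decagon and the covers of elliptic curves branched over torsion points.

Veech surfaces are dense in both strata. But the projectivized strata have dimensions $3$ and $4$, so an algebraic curve is unlikely to meet any given Teichm\"uller curve. Can it meet infinitely many of them? The Zilber--Pink principle, proposed for strata by Klingler and Lerer \cite[Sec.~2.3]{KL22}, suggests that this should happen only for special curves. We prove finiteness for every curve over $\Qbar$ that is generic in the following sense.

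\begin{defn}
Let $S$ be a smooth irreducible curve over $\Qbar$. An abelian scheme $A\to S$ of relative dimension $2$ is \defi{Hodge generic} if it is not isotrivial and its geometric generic fiber has endomorphism ring $\Z$.
\end{defn}

\begin{theorem}\label{thm:main}
Let $X\to S$ be a smooth projective family of genus $2$ curves over $\Qbar$ whose Jacobian is Hodge generic. Let $\omega$ be a regular relative $1$-form, defined over $\Qbar$ and nonzero on each fiber. Then $(X_t,\omega_t)$ is a Veech surface for only finitely many $t\in S(\C)$.
\end{theorem}

There is no hypothesis on the degenerate fibers. Here are two consequences.

\begin{cor}\label{cor:M2}
An irreducible curve in $\cM_2$ that is defined over $\Qbar$ and lies in no Humbert surface meets $\bigcup_D W_D$ in a finite set.
\end{cor}

\begin{cor}\label{cor:periods}
Let $X_t\colon y^2=f_t(z)$, with $\deg f_t=5$, be a smooth family over $S$ whose Jacobian is Hodge generic.
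\begin{enumerate}
\item For all but finitely many $t\in S(\C)$, the $\GL_2^+(\R)$-orbit of $(X_t,dz/y)$ is dense in $\cH(2)$.
\item For all but finitely many $t\in S(\Qbar)$, the four integrals of $dz/y$ over a basis of $\HH_1(X_t,\Z)$ are linearly independent over $\Qbar$.
\end{enumerate}
\end{cor}

Earlier finiteness theorems in strata bound the number of orbit closures (\cite{BHM16}, \cite{EFW18}, \cite{BU24}), or the number of arithmetic points on a Teichm\"uller curve \cite{KL22}. In Theorem~\ref{thm:main} the intersections are isolated points without complex multiplication, and the difficulty is to show that their Galois orbits are large. The closest results concern Hodge generic curves in the Siegel threefold $\cA_2$. Daw and Orr \cite{DO} proved the Zilber--Pink conjecture for those with a totally degenerate fiber, and the general case is proved in \cite{OAI}. These theorems treat fibers whose endomorphism ring has rank greater than $2$. The Jacobian of a Veech surface usually has an endomorphism ring of rank exactly $2$. Such fibers are dense in $S(\C)$, and their Galois orbits are left open in \cite[Rem.~1.5]{DO}.

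Our starting point is that the eigenform condition gives a height bound for these fibers. Let $A\to S$ be Hodge generic, and let $\omega$ be an invariant relative $1$-form over $\Qbar$, nonzero on each fiber. We call $t\in S(\C)$ an \defi{eigenform point} if $\omega_t$ is an eigenvector of some element of $\End(A_t)\setminus\Z$. After a finite base change, $A$ extends to a semiabelian scheme $\cG$ over the smooth completion $\Sbar$. Let $\Omega=(\Lie\cG)^\vee$ be the Hodge bundle, and let $\cL\subset\Omega$ be the line subbundle containing $\omega$.

\begin{theorem}\label{thm:eigen}
The set of eigenform points is finite in each of the following cases:
\begin{enumerate}
\item some fiber of $\cG$ is not an abelian variety;
\item the vector bundle $\Omega\otimes\cL^{-1}$ is ample.
\end{enumerate}
\end{theorem}

In both cases we bound the height of $t$ by a power of the logarithm of the discriminant of $\End(A_t)$. The effective form of Faltings' theorem due to Masser and W\"ustholz bounds this discriminant by a power of the height and the degree of $t$. Together the two bounds force the degree to be large, and we conclude by the counting strategy of Pila and Zannier \cite{PZ08}. In case (1) we use a level structure, by a device adapted from \cite{OAI}, to concentrate the height at finitely many places. There we apply lower bounds for linear forms in periods. One of these is $p$-adic, and we prove it in Proposition~\ref{prop:padic}. A family of curves that falls under neither case lies in $\cH(1,1)$, and we treat it using the relative period between the two zeros of $\omega$.

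For instance, our results apply to the pencil
\begin{displaymath}
y^2=z(z-1)(z-3)(z-7)(z-t).
\end{displaymath}

Our finiteness statements are not effective. We do not treat curves inside a Humbert surface, or curves not defined over $\Qbar$, and we do not know whether Theorem~\ref{thm:eigen} holds when both of its conditions fail. The main theorem of the preprint \cite{OAI} is used only to discard the fibers whose endomorphism ring has rank greater than $2$.

Section~\ref{sec:endo} fixes notation and recalls the endomorphism estimates. The height bounds are proved in Section~\ref{sec:complete} for families without degeneration and in Section~\ref{sec:degenerate} for the others. Section~\ref{sec:count} contains the counting argument and the proofs of the statements above, and Section~\ref{sec:example} returns to the pencil.

\section{Endomorphism estimates and heights}\label{sec:endo}

We regard $\Qbar$ as a subfield of $\C$. The statements of Section~\ref{intro} are unaffected if we remove finitely many points from $S$ or pass to a finite cover. Theorem~\ref{thm:eigen} is also invariant under isogeny. We may therefore assume that $A$ is principally polarized and that all data are defined over a number field $K$. By Gabber's lemma \cite{Del85}, we may also assume that $\cG$ extends to a semiabelian scheme, still written $\cG$, over a normal projective model $\cS$ of $\Sbar$ over $\cO_K$.

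We enlarge $K$ by finite extensions when convenient. The letter $c$ and the constants implied by $\ll$ and $O(\cdot)$ are positive, may change from line to line, and do not depend on the point $t$.

\subsection{Monodromy}

Every proper special subvariety of $\cA_2$ parametrizes surfaces with extra endomorphisms. So the generic Mumford--Tate group of $A$ is $\mathrm{GSp}_4$. The connected algebraic monodromy group is a nontrivial normal subgroup of $\Sp_4$ \cite[Thm.~1]{And92}, and hence equals $\Sp_4$. The same holds for every complex embedding of $K$.

\begin{lemma}\label{lem:indep}
The four periods of $\omega$, as germs of holomorphic functions on $S(\C)$, are algebraically independent over $\C$. The form $\omega$ and its Gauss--Manin derivatives span $\HH^1_\dR(A/S)$ at the generic point.
\end{lemma}
\begin{proof}
The Zariski closure in $\C^4$ of the image of the multivalued period vector is nonzero and stable under monodromy. It is therefore stable under $\Sp_4(\C)$, so it is $\C^4$. The second assertion holds because the connection is irreducible.
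\end{proof}

\subsection{Heights}

Let $h\geq 1$ be a Weil height on $\Sbar(\Qbar)$ attached to an ample line bundle $M$, and write $d=d(t)=[K(t):K]$. For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put $w_v=[F_v:\Q_v]/[F:\Q]$.

Let $P\in\Sbar(K)$, and let $x\in K(\Sbar)$ be a local parameter at $P$. For each place $v$ of $K$, choose a $v$-adic neighborhood $U_v$ of $P$ that $x$ identifies with a disc of radius at most $1$. For almost all $v$ we take $U_v$ to be the residue class of $P$. For $t\neq P$ in $\Sbar(F)$ and a place $v$ of $F\supset K$, put
\begin{displaymath}
m_v(t)=\begin{cases}-\log|x(t)|_v&\text{if } t\in U_v,\\ 0&\text{otherwise.}\end{cases}
\end{displaymath}
The sum $\sum_v w_vm_v$ is a Weil height for the ample divisor $P$. Hence
\begin{equation}\label{eq:local}
h(t)\ll 1+\sum_v w_v m_v(t)\ll h(t).
\end{equation}
We are free to shrink finitely many $U_v$, and we assume $m_v\geq1$ on $U_v$ for archimedean $v$. When working at $P$ we multiply $\omega$ by a rational function, so that it generates $\cL$ at $P$.

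\subsection{The discriminant of an eigenform point}

A point with $\End(A_t)\neq\Z$ is algebraic, since its image in $\cA_2$ lies on a special subvariety that does not contain the image of $S$. If $\End(A_t)$ has rank greater than $2$, this subvariety can be chosen of dimension at most $1$.

\begin{theorem}[{\cite[Thm.~1.3]{OAI}}]\label{thm:ZP}
An irreducible curve in $\cA_2$ over $\Qbar$ that lies in no proper special subvariety meets the union of the special subvarieties of dimension at most $1$ in a finite set.
\end{theorem}

It therefore suffices to study the set $\Sigma$ of eigenform points for which $\End(A_t)$ has rank $2$. This set is stable under $\Gal(\Qbar/K)$.

Let $t\in\Sigma$ and write $\End(A_t)=\Z[\mu]$. By the classification of endomorphism algebras of complex abelian surfaces, $\Q[\mu]$ is a real quadratic field or $\Q\times\Q$, and the Rosati involution is trivial on it. Let $D=D(t)>0$ be the discriminant of $\Z[\mu]$. Subtracting an integer from $2\mu$, we obtain an endomorphism $\lambda$ with
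\begin{displaymath}
\lambda^2=D,\qquad \lambda^*\omega_t=\delta\,\omega_t,\qquad \delta^2=D.
\end{displaymath}
The pair $(\lambda,\delta)$ is unique up to a common sign. The operator $\lambda$ is self-adjoint for the polarization and for the Hodge metric. Its eigenvalues on $\Omega_t$ are $\delta$ and $-\delta$. On $\HH_1(A_t,\R)$ it has two orthogonal symplectic eigenplanes, and the one for $-\delta$ is the kernel of $\gamma\mapsto\int_\gamma\omega_t$.

We write $F$ for the field generated over $K(t)$ by $\delta$ and the field of definition of $\mu$, so that $[F:K(t)]\leq4$. Each value of $D$ occurs for only finitely many $t$, because $A$ is Hodge generic.

\begin{theorem}[Masser--W\"ustholz]\label{thm:MW}
Let $k$ be a number field of degree $e$, and let $h_{\mathrm{Fal}}$ denote the stable Faltings height.
\begin{enumerate}
\item If $B/k$ is a principally polarized abelian surface, the discriminant of the Rosati trace form on $\End_{\Qbar}(B)$ is at most $c\max(e,h_{\mathrm{Fal}}(B))^c$.
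\item If $E,E'$ are isogenous elliptic curves over $k$, there is an isogeny $E\to E'$ of degree at most $c\max(e,h_{\mathrm{Fal}}(E))^c$.
\end{enumerate}
Here $c$ is an absolute constant.
\end{theorem}

See \cite{MW94} for (1), and \cite{GR14} for an explicit form of (2). Since $h_{\mathrm{Fal}}(A_t)\ll h(t)$, part (1) gives
\begin{equation}\label{eq:MW}
D\ll (d\,h(t))^c\qquad\text{for } t\in\Sigma.
\end{equation}

\section{Height bounds for families without degeneration}\label{sec:complete}

Throughout this section $\cG$ is an abelian scheme over $\Sbar$.

\subsection{The ample case}

The following argument compares the degrees of two bundles, in the spirit of the asymmetry argument of Habegger and Pila \cite{HP12}.

\begin{prop}\label{prop:ample}
If $\Omega\otimes\cL^{-1}$ is ample, then $h(t)\ll\log(2D)$ for $t\in\Sigma$.
\end{prop}
\begin{proof}
Give $\Omega$ the norms defined by $\cG/\cS$ at the finite places, and the Hodge metrics at the infinite places. The latter are continuous on all of $\Sbar$. Give $\cL$ the induced norms, and give $M$ an adelic metric defining $h$ up to $O(1)$.

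The operator $\pi=\lambda^*+\delta$ is a nonzero map $\Omega_t\to\cL_t$. The pullback of $\cG$ along $t\in\cS(\cO_F)$ is the connected N\'eron model of $A_t$, so $\lambda$ extends to it. Thus $\|\pi\|_v\leq1$ for finite $v$. For infinite $v$ we have $\|\pi\|_v=2\sqrt D$, by self-adjointness.

Choose $n$ such that $\mathrm{Sym}^n(\Omega\otimes\cL^{-1})\otimes M^{-1}$ is generated by finitely many global sections. One of them pairs with $\pi^n$ to give a nonzero element $s\in M_t^{-1}$. We have $\|s\|_v\leq C_v\|\pi\|_v^n$, where $C_v$ depends only on the place of $K$ below $v$, and $C_v=1$ for almost all such places. Therefore
\begin{displaymath}
h(t)+O(1)=\sum_v w_v\log\|s\|_v\leq n\log(2\sqrt D)+O(1).\qedhere
\end{displaymath}
\end{proof}

\subsection{A dichotomy for Jacobians}

Suppose that $A$ is the Jacobian of a family $X\to S$. After a base change, we may write the generic fiber as $y^2=f(z)$, with $\omega$ proportional to $dz/y$. Here $f=\prod_i(z-e_i)$ has its roots in $\Qbar(S)$. Its degree is $5$ if $\omega$ has a double zero, and $6$ otherwise. In degree $6$ the zeros of $\omega$ are the two points $\infty_\pm$ at infinity, and
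\begin{displaymath}
\xi=[\infty_+-\infty_-]
\end{displaymath}
is a nonzero section of $\cG$ over $\Sbar$.

\begin{prop}\label{prop:dichotomy}
Either $\deg\cL<0$, or $\deg f=6$ and $\xi(P)=0$ for some $P\in\Sbar$.
\end{prop}
\begin{proof}
Let $\Delta=\prod_{i<j}(e_i-e_j)^2$, and put
\begin{displaymath}
\sigma=\begin{cases}\Delta^3\,(dz/y)^{\otimes40}&\text{if }\deg f=5,\\ \Delta\,(dz/y)^{\otimes15}&\text{if }\deg f=6.\end{cases}
\end{displaymath}
This is a rational section of a positive power of $\cL$. Up to sign, it is unchanged when we replace $z$ by $az+b$ and rescale $y$ to keep $f$ monic.

Fix $P\in\Sbar$ and extend $\ord_P$ to an algebraic closure of the local field. Normalize $z$ so that the $e_i$ are integral and not all congruent. No disc contains a nonempty proper subset of the roots of even size. Otherwise the double cover would split over an annulus with branch points on both sides, and the Jacobian would have a toric part at $P$. So the residue classes of the roots have odd sizes. Moreover, in a class of size $3$ the three differences have the same valuation. Three cases remain.

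\emph{All classes have size $1$.} The fiber at $P$ is smooth, and $\ord_P\sigma=0$.

\emph{One class has size $3$ and the others have size $1$.} Let $e_1$ belong to the large class, and let $\nu>0$ be the valuation of the differences in it. Then $\ord_P\Delta=6\nu$. The substitution $z=e_1+u^2Z$, with $\ord_Pu=\nu/2$, exhibits a genus $1$ component of the stable fiber on which $u\,dz/y$ is regular and nonzero. Local sections of $\Omega$ are regular along every component, so $\ord_P(dz/y)\leq-\nu/2$. Hence $\ord_P\sigma\leq-2\nu$ in degree $5$, and $\ord_P\sigma\leq-3\nu/2$ in degree $6$.

\emph{The degree is $6$ and the sizes are $(3,3)$ or $(5,1)$.} The reduction $y^2=(z-a)^i(z-b)^j$ has $i$ and $j$ odd. It is an irreducible rational curve on which $\infty_\pm$ are smooth points. In a suitable semistable model the two sections therefore meet the same rational component. The special fiber is of compact type, so $\xi(P)=0$.

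If only the first case occurred, the cross-ratios of the branch points would have no zeros or poles, and $X$ would be isotrivial. So if the third case does not occur, the divisor of $\sigma$ has negative degree.
\end{proof}

\subsection{Covers of elliptic curves}

Suppose now that $\xi(P)=0$. Let $\Sigma_\xi$ be the set of $t\in\Sigma$ such that $\delta\in\Z$ and $(\lambda+\delta)\xi(t)$ is torsion. It is stable under $\Gal(\Qbar/K)$.

\begin{prop}\label{prop:torsion}
For $t\in\Sigma_\xi$ we have $h(t)\ll\log(2d)$.
\end{prop}
\begin{proof}
Let $\log\xi$ be the germ of a section of $\Lie\cG$ that vanishes at $P$ and exponentiates to $\xi$. Put
\begin{displaymath}
\rho(x)=\omega(\log\xi)=\sum_{j\geq1}a_jx^j\in K[[x]].
\end{displaymath}
We claim that $\rho\neq0$. Continuation along a loop adds a period $\gamma$ to $\log\xi$. If $\rho=0$, then $\int_\gamma\omega$ vanishes identically, so $\gamma=0$ by Lemma~\ref{lem:indep}. Then $\log\xi$ is single valued. For each $k\geq1$, the map $\exp(k^{-1}\log\xi)$ is a section of a finite \'etale cover of $S$, and so is algebraic. Thus $\xi$ is infinitely divisible in $A(\C(S))$. This group is finitely generated by the Lang--N\'eron theorem, so $\xi=0$, a contradiction.

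Let $k$ now denote the order of vanishing of $\rho$. Let $t\in\Sigma_\xi$ with $t\neq P$, and let $n$ be the order of $(\lambda+\delta)\xi(t)$. We estimate the terms of \eqref{eq:local}.

Let $v\mid p$ be finite, with $t\in U_v$. After finitely many discs have been shrunk, $\rho(x(t))$ is the value of $\omega_t$ on the $p$-adic logarithm of $\xi(t)$. The logarithm kills torsion and commutes with endomorphisms. Hence $2\delta\rho(x(t))=0$. At any fixed place of $K$ we can exclude this by shrinking $U_v$ further.

At almost all places, $p>2k$ and $a_k$ is a unit. Also, $\rho$ is obtained by substituting integral series without constant term into the primitive of an integral closed form, so that $|a_j|_v\leq\max_{i\leq j}|i|_v^{-1}$. If $\rho(x(t))=0$, there is a $j>k$ with $|a_j|_v|x(t)|_v^{j-k}\geq1$. Then $j\geq p$, and
\begin{displaymath}
\frac{\log p}{[F:\Q]}\leq m_v(t)\leq\frac{\log j}{j-k}\ll\frac{\log p}{p}.
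\end{displaymath}
So $p\ll d$. The finite places therefore contribute $\ll\sum_{p\ll d}(\log p)/p\ll\log(2d)$.

Let $v$ be archimedean, with $t\in U_v$. We may assume that $\rho(x(t))\neq0$. Then $2\delta n\rho(x(t))$ is a nonzero period of $\omega_t$. Write $u_\gamma=\int_\gamma\omega_t$. For $\gamma,\gamma'\in\HH_1(A_t,\Z)$ we have
\begin{displaymath}
\Ima(\overline{u}_\gamma u_{\gamma'})=\pm\frac{\|\omega_t\|^2}{2\delta}\,\langle\gamma,(\lambda+\delta)\gamma'\rangle,
\end{displaymath}
where $\|\omega_t\|^2$ is the area given by Riemann's bilinear relation. Indeed, both sides are alternating forms whose kernel is the eigenplane for $-\delta$, and they agree on a symplectic basis of the other eigenplane. So the nonzero values of the left side are $\gg D^{-1/2}$ in absolute value. The periods along a flat basis are bounded on $U_v$ and span $\C$ over $\R$. Hence every nonzero period has absolute value $\gg D^{-1/2}$. This gives $|\rho(x(t))|\gg(nD)^{-1}$, and so $m_v(t)\ll\log(2nD)$.

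We have proved that $h(t)\ll\log(2dnD)$. It remains to bound $n$. The elliptic curve $E=(\lambda+\delta)A_t$ is defined over $F$ and has an $F$-point of order $n$. It has no complex multiplication, since $\End(A_t)$ has rank $2$. The surface $A_t$ maps onto $E\times(\lambda-\delta)A_t$ with kernel killed by $2\delta$, so $h_{\mathrm{Fal}}(E)\ll h(t)+\log(2D)$. A cyclic isogeny from $E$ has minimal degree among the isogenies to its target. Theorem~\ref{thm:MW}(2) and \eqref{eq:MW} thus give $n\ll(d\,h(t))^c$. Hence $h(t)\ll\log(2d\,h(t))$, and the proposition follows.
\end{proof}

\section{Height bounds for degenerating families}\label{sec:degenerate}

Here we establish the estimate behind case (1) of Theorem~\ref{thm:eigen}.

\begin{theorem}\label{thm:degenerate}
Suppose that some fiber of $\cG\to\Sbar$ has toric rank $r\geq1$. Then $h(t)\ll(\log 2D)^c$ for $t\in\Sigma$.
\end{theorem}

\subsection{Linear forms in periods}

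We need three tools. The first is elementary.

\begin{lemma}\label{lem:zeros}
Let $V$ be a finite-dimensional normed space of analytic functions on a disc around $0$ in $\C$ or $\C_p$. Let $\Psi\in V$ be nonzero, with first nonzero Taylor coefficient $a$. Then every zero $x\neq0$ of $\Psi$ satisfies $|x|\gg|a|/\|\Psi\|$.
\end{lemma}
\begin{proof}
The orders of vanishing at $0$ of the nonzero elements of $V$ are bounded. Cauchy's inequalities on a smaller disc give $|a|\ll\|\Psi\|$. They also give $|\Psi(x)-ax^k|\ll\|\Psi\|\,|x|^{k+1}$ near $0$, where $k$ is the order of $\Psi$.
\end{proof}

\begin{theorem}[\cite{PW88}, \cite{HK91}]\label{thm:linear}
Let $G$ be a commutative algebraic group over $\Qbar$. Let $\theta_1,\dots,\theta_k$ be the coordinates, in a $\Qbar$-basis of $\Lie G$, of a complex logarithm of a point of $G(\Qbar)$. For each $e$ there is a constant $c$ with the following property. If $\beta_1,\dots,\beta_k$ are algebraic numbers of degree at most $e$ and logarithmic height at most $B$, then either $\sum\beta_i\theta_i=0$ or $\log|\sum\beta_i\theta_i|\geq-c(1+B)^c$.
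\end{theorem}

The third tool is a $p$-adic counterpart of Theorem~\ref{thm:linear}. Let $G$ be an extension of an elliptic curve $E$ by $\Gm$ over $K$. Let $v\mid p$ be a place where $E$ has potentially multiplicative reduction. Over $\C_p$ there is a uniformization
\begin{equation}\label{eq:unif}
G^{\mathrm{an}}=\Gm^2/\langle(a,q)\rangle,\qquad |q|<1,
\end{equation}
in which the first factor is the torus of $G$.

\begin{prop}\label{prop:padic}
Let $\eta$ be an invariant form on $G$, defined over $K$, whose pullback under \eqref{eq:unif} is $dz_1/z_1+\theta\,dz_2/z_2$. Then every algebraic number $\kappa\neq\theta$ of degree at most $2$ and logarithmic height $B$ satisfies
\begin{displaymath}
\log|\theta-\kappa|_v\geq-c\,(1+B)^{24}.
\end{displaymath}
\end{prop}

The proof uses $p$-adic theta functions in the manner of Bertrand \cite{Ber77}, and extrapolates on derivatives as in the periodic case of \cite{PW88}.

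\begin{proof}
If $\theta\in\Q$, this is Liouville's inequality, so assume $\theta\notin\Q$. Put $R=\lceil B\rceil$ and $\varepsilon=\theta-\kappa$. By Northcott's theorem we may assume that $R$ is large. We suppose that $\log|\varepsilon|_v\leq-R^{24}$ and seek a contradiction. Implied constants do not depend on $\kappa$. Put
\begin{displaymath}
L=R^{14},\qquad T_0=R^{19},\qquad T=R^{22}.
\end{displaymath}

The group $H=G\times\Gm$ is uniformized by $\Gm^3$. Write $\partial_i=z_i\,\partial/\partial z_i$. The vectors $\partial_1,\partial_3\in\Lie H$ are defined over $K$. Let $\cD_2\in\Lie G$ be a $K$-rational vector spanning $\ker\eta$. Then $\partial_2=\theta\partial_1+\tau\cD_2$ for some $\tau\in\C_p^\times$. Put $\cD_1=\partial_3+\kappa\partial_1$ and $\cD_0=\cD_1+\tau\cD_2$. Then
\begin{equation}\label{eq:direction}
\partial_2+\partial_3=\cD_0+\varepsilon\partial_1.
\end{equation}
The plane $W=\langle\cD_1,\cD_2\rangle$ is the kernel of $\eta-\kappa\,dz_3/z_3$.

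Compactify $H$ as a $\PP^1\times\PP^1$-bundle over $E$, and fix a projective embedding over $K$. The homogeneous coordinates pull back to Laurent polynomials in $z_1,z_3$ whose coefficients are theta functions of $z_2$. So they are analytic functions $\Theta_0,\dots,\Theta_n$ on $\Gm^3$ satisfying
\begin{displaymath}
\log|\Theta_i(z)|\leq c\Big(1+\sum_j(\log|z_j|)^2\Big).
\end{displaymath}
We may assume that $\Theta_0(1)\neq0$.

\emph{Step 1: the auxiliary function.} Let $Q$ be a form of degree $L$, and put $\Phi=Q(\Theta)$. For $i+j\leq3T$, the number $\cD_1^i\cD_2^j(\Phi/\Theta_0^L)(1)$ is a linear form over $K(\kappa)$ in the coefficients of $Q$. The invariant derivations preserve the coordinate ring of an affine neighborhood of the origin, so this linear form has logarithmic height $O(T(B+\log T))=O(R^{23})$.

There are $\gg L^3=R^{42}$ monomials of degree $L$ that are linearly independent on $H$, while $2T_0T=2R^{41}$. By Siegel's lemma there is a form $Q$, not identically zero on $H$, with integer coefficients of size $\exp(O(R^{23}))$, for which these numbers vanish whenever $i<T_0$ and $j<2T$. By Leibniz's rule the corresponding derivatives of $\Phi$ vanish. Hence
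\begin{equation}\label{eq:vanish}
\cD_0^i\cD_2^j\Phi(1)=0\qquad\text{for } i<T_0,\ j\leq T.
\end{equation}

\emph{Step 2: extrapolation.} For $j\leq T$ put $\varphi_j(z)=(\cD_2^j\Phi)(1,z,z)$. The $\partial_i$ do not increase Gauss norms, and the $\cD_i$ are combinations of them with $v$-adically bounded coefficients. By \eqref{eq:direction},
\begin{equation}\label{eq:compare}
\big|(z\,d/dz)^i\varphi_j(1)-\cD_0^i\cD_2^j\Phi(1)\big|_v\leq|\varepsilon|_v\,e^{O(T)}\qquad\text{for } i,j\leq T.
\end{equation}
We have $|i!|_v^{-1}\leq e^{O(i)}$. So by \eqref{eq:vanish}, the first $T_0$ Taylor coefficients of $\varphi_j$ at $z=1$ have absolute value at most $\exp(-R^{24}/2)$.

Write $\varphi_j=\sum_{l\in\Z}b_lz^l$. For every $s\geq1$, Cauchy's inequality gives
\begin{displaymath}
\log|b_l|_v\leq O(T)+O(Ls^2)-s|l|.
\end{displaymath}
Put $k=\lfloor T_0/2\rfloor$, and take for $s$ a small constant multiple of $T_0/L$. Since $T_0^2/L=R^{24}$, we get $\log|b_l|_v\leq-cR^{24}$ for all $|l|\geq k$.

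It follows that the first $T_0$ Taylor coefficients at $z=1$ of the polynomial $z^k\sum_{|l|<k}b_lz^l$ are at most $\exp(-cR^{24})$. This polynomial has degree less than $T_0$, so its Gauss norm satisfies the same bound. Hence so do all the $b_l$. Now \eqref{eq:compare} and the relation $\cD_1=\cD_0-\tau\cD_2$ give
\begin{displaymath}
\log|\cD_1^i\cD_2^j\Phi(1)|_v\leq-cR^{24}\qquad\text{for } i+j\leq T.
\end{displaymath}
If one of these numbers is nonzero, choose one with $i+j$ minimal and divide it by $\Theta_0(1)^L$. The result is a nonzero element of $K(\kappa)$ of logarithmic height $O(R^{23})$. This contradicts Liouville's inequality. So $Q$ vanishes at the origin to order greater than $T$ along $W$.

\emph{Step 3: the zero estimate.} By Philippon's theorem \cite[Thm.~2.1]{Phi86}, there is a connected algebraic subgroup $H'\neq H$ such that
\begin{displaymath}
T^{\dim W/(W\cap\Lie H')}\,L^{\dim H'}\deg H'\ll L^3.
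\end{displaymath}
If $\Lie H'\not\subset W$, the exponent of $T$ is $3-\dim H'$. This is impossible because $T/L=R^8$. The case $H'=0$ is impossible because $T^2/L^3=R^2$. Thus $0\neq\Lie H'\subset W$.

Suppose that $H'\cap G$ is infinite. Then $G$ has a one-dimensional subgroup tangent to $\ker\eta$, and the torus of $G$ maps onto the quotient. So $\eta$ is a rational multiple of $d\chi/\chi$ for a character $\chi$ of $G$. Since $\chi$ pulls back to a monomial, $\theta\in\Q$, which we have excluded.

Hence $H'$ is isogenous to the last factor of $H$. It is therefore a subtorus $z\mapsto(z^\alpha,1,z^\beta)$, with $\alpha,\beta$ coprime integers, and $\kappa=\alpha/\beta$. Now $\max(|\alpha|,|\beta|)\ll\deg H'\ll L^3$. So $B\ll\log R$, which is false for large $R$.
\end{proof}

\subsection{Choice of the boundary point}

By strong approximation \cite{MVW84}, there is a prime $\ell$ such that the monodromy group surjects onto $\Sp_4(\F_\ell)$. Replace $S$ by the corresponding cover. Then the $\ell$-torsion sections of $A$ form a symplectic space $Y\cong\F_\ell^4$. We may assume that they are defined over $K$, as are the points of $\Sbar\setminus S$.

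Let $P\in\Sbar$ be a point where $\cG$ has toric rank $r$, and let $Y_P\subset Y$ consist of the sections that extend to $\cG$ near $P$. This is a hyperplane if $r=1$, and a Lagrangian plane if $r=2$. The deck group acts transitively on subspaces of either kind, so each subspace of the relevant kind is $Y_P$ for some $P$.

An endomorphism of $Y$ that preserves all hyperplanes, or all Lagrangian planes, preserves all lines and is a scalar. For $t\in\Sigma$, the endomorphism $\mu$ is not a scalar on $A_t[\ell]=Y$, because $\Z[\mu]/\ell$ acts faithfully. We can therefore choose $P$, from a fixed finite set, so that
\begin{equation}\label{eq:choice}
\mu(Y_P)\not\subset Y_P.
\end{equation}
We fix $P$ and consider the points $t\in\Sigma$ that satisfy \eqref{eq:choice}. For a finite place $v$, let $r_v\geq r$ be the toric rank of $\cG$ at the reduction of $P$. We have $r_v=r$ for almost all $v$.

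\begin{lemma}\label{lem:integral}
After finitely many of the discs have been shrunk, $m_v(t)=0$ at every finite place with $r_v=r$.
\end{lemma}
\begin{proof}
We may assume that all points of $U_v$ have the same reduction as $P$. We may also assume that each $y\in Y_P$ takes integral values in $\cG$ on $U_v$. For almost all $v$ this follows by spreading out $y$. At any other place with $r_v=r$, the group scheme $\cG_P[\ell]$ has constant rank over the valuation ring, so it is finite. Then $y(P)$ is integral, and so is $y$ on a small disc around $P$.

Suppose that $t\in U_v$, and let $\cO_v$ be the valuation ring of $F_v$. The group $\cG_t(\cO_v)[\ell]$ contains $Y_P$ and has order at most $\ell^{4-r}$, so it equals $Y_P$. But $\mu$ extends to the connected N\'eron model $\cG_t$, and so preserves this group. This contradicts \eqref{eq:choice}.
\end{proof}

The remaining places lie over a fixed finite set of places of $K$. By \eqref{eq:local}, Theorem~\ref{thm:degenerate} follows once we show that at each of them $m=m_v(t)$ satisfies
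\begin{equation}\label{eq:goal}
m\ll(\log 2Dm)^c\qquad\text{whenever } m\geq1.
\end{equation}
In the rest of this section, we call an algebraic number \defi{small} if it has bounded degree and logarithmic height $\ll\log(2Dm)$.

\subsection{Archimedean places}

Fix a flat symplectic basis of $\HH_1$ on the slit disc. Let $N$ be the logarithm of the local monodromy, so that $N^2=0$ and $N$ has rank $r$. For $\gamma\in\HH_1\otimes\C$ we have
\begin{equation}\label{eq:expansion}
u_\gamma(x):=\int_\gamma\omega=g_\gamma(x)+\frac{\log x}{2\pi i}\,g_{N\gamma}(x),
\end{equation}
where $g_\gamma$ is holomorphic at $0$ and linear in $\gamma$.

At $t$, the basis vectors and their duals have Hodge norm $\ll\sqrt m$ \cite{Sch73}, and $\lambda$ has operator norm $\sqrt D$. So the matrix of $\lambda$ has integer entries
\begin{equation}\label{eq:entries}
|\lambda_{ij}|\ll m\sqrt D.
\end{equation}
The plane $\Pi=\ker(\lambda+\delta)\subset\HH_1\otimes\Q(\delta)$ thus has a basis with small coordinates. We have $u_\gamma(x(t))=0$ for all $\gamma\in\Pi$. We now construct a function $\Psi$ that is holomorphic at $0$ and vanishes at $x(t)$.

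Suppose first that $\Pi\cap\ker N\neq0$, which is always so when $r=1$. Choose a nonzero vector $\gamma$ in this intersection with small coordinates, and put $\Psi=u_\gamma$. Then $\Psi\neq0$ by Lemma~\ref{lem:indep}.

The integral cycles in $\ker N$ extend across $P$, where they form $\HH_1(\cG_P(\C),\Z)$. We differentiate under the integral sign, using the Gauss--Manin connection of the smooth morphism $\cG\to\Sbar$. The Taylor coefficients of the periods along these cycles are then integrals of classes in $\HH^1_\dR(\cG_P/\Qbar)$. Such classes are the invariant forms on the universal vector extension of $\cG_P$. Hence each Taylor coefficient of $\Psi$ of bounded order is a linear form, with small coefficients, in the coordinates of a basis of the period lattice of this fixed group.

Suppose next that $\Pi\cap\ker N=0$. Then $r=2$. We may assume that our basis is $\alpha_1,\alpha_2,\beta_1,\beta_2$, with the $\alpha_j$ spanning $\ker N$. The plane $\Pi$ has a basis $\gamma_i=\beta_i+\sum_ja_{ij}\alpha_j$ with small $a_{ij}$. Near $P$ the family is a quotient of $\Gm^2$, and
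\begin{displaymath}
u_{\alpha_j}=2\pi i\,\phi_j(x),\qquad u_{\beta_i}=\sum_j\phi_j(x)\log q_{ij}(x).
\end{displaymath}
Here $\phi_j\in\Qbar[[x]]$ and $q_{ij}\in\Qbar((x))^\times$, because this uniformization agrees with the formal one over $\Qbar[[x]]$ (see \cite[Ch.~III]{FC90}, \cite[Sec.~3]{DO}).

Put $b_{ij}=\ord_0q_{ij}$ and $\psi_i=\sum_jb_{ij}\phi_j$. Then $\psi_i$ is the coefficient of $\log x$ in $u_{\gamma_i}$. So
\begin{displaymath}
\Psi=\psi_2u_{\gamma_1}-\psi_1u_{\gamma_2}
\end{displaymath}
is holomorphic at $0$. The matrix $(b_{ij})$ is positive definite, so $\Psi$ is a nonzero quadratic form in the periods of $\omega$. Thus $\Psi\neq0$ by Lemma~\ref{lem:indep}. Each of its Taylor coefficients of bounded order is a linear form, with small coefficients, in $1$, $2\pi i$ and the logarithms of the leading coefficients of the $q_{ij}$.

In both cases $\Psi$ lies in a fixed finite-dimensional space, and $\|\Psi\|\ll(Dm)^c$. Its order at $0$ is therefore bounded. By Theorem~\ref{thm:linear}, applied to a product of the groups just described, its first nonzero Taylor coefficient has absolute value at least $\exp(-c(\log 2Dm)^c)$. Lemma~\ref{lem:zeros} now gives \eqref{eq:goal}.

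\subsection{Finite places with $r=1$ and $r_v=2$}

At such a place $G=\cG_P$ is an extension by $\Gm$ of an elliptic curve with multiplicative reduction. Consider the completed local ring of $\cS$ at the reduction of $P$. After an unramified extension, the formal completion of $\cG$ over this ring is a split torus of rank $2$. We apply the degeneration theory of \cite[Ch.~II--III]{FC90} (see also \cite{BL91}) and restrict to a small disc $U_v$. This gives uniformizations $\Gm^2\to\cG_x^{\mathrm{an}}$ with the following properties.
\begin{itemize}
\item The form $\omega$ pulls back to $u_1(x)\,dz_1/z_1+u_2(x)\,dz_2/z_2$, where $u_1,u_2$ are analytic on $U_v$ and do not both vanish at $0$.
\item For $x\neq0$ the periods form a symmetric matrix $(q_{ij}(x))$ of meromorphic functions, and the real matrix $J(x)=(-\log|q_{ij}(x)|_v)$ is positive definite.
\item At $x=0$ we obtain \eqref{eq:unif}, after a change of basis of the torus. In particular $u_1(0)$ is algebraic.
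\end{itemize}

Every nontrivial constant linear combination of $u_1$ and $u_2$ is a nonzero function. To see this, pull a de Rham class back to the unit circle in the $i$-th factor of $\Gm^2$ and take its residue. This defines two functionals on $\HH^1_\dR$ over the punctured disc, with values $u_1$ and $u_2$ on $\omega$. They are horizontal, by functoriality of the Gauss--Manin connection, and they are independent on $\Omega$. A constant combination that kills $\omega$ kills all its derivatives, so it is trivial by Lemma~\ref{lem:indep}.

After shrinking $U_v$, we have $J(x)=J_0-J_1\log|x|_v$ for constant matrices $J_0$ and $J_1$, with $J_1$ positive semidefinite. So the eigenvalues of $J(x(t))$ are $\gg1$ and $\ll m$. The endomorphism $\lambda$ lifts to $\Gm^2$. It acts on the character lattice by an integer matrix $\Lambda$ that is self-adjoint for $J(x(t))$ and has eigenvalues $\pm\delta$. Hence the entries of $\Lambda$ are $\ll\sqrt{Dm}$.

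The pullback of $\omega_t$ is killed by $\Lambda-\delta$. A nonzero row of this matrix gives small numbers $a_1,a_2\in\Q(\delta)$, not both zero, such that
\begin{displaymath}
\Psi=a_1u_1+a_2u_2
\end{displaymath}
vanishes at $x(t)$. We have just seen that $\Psi\neq0$.

If $\Psi(0)=0$, then $\Psi$ is a multiple of the fixed function $u_2(0)u_1-u_1(0)u_2$. Its zeros are isolated, so $m\ll1$. If $\Psi(0)\neq0$, then
\begin{displaymath}
\log|\Psi(0)|_v\geq-c(\log 2Dm)^{24}.
\end{displaymath}
When $a_2u_1(0)=0$ this is Liouville's inequality. Otherwise it follows from Liouville's inequality for $a_2$ and from Proposition~\ref{prop:padic}, with $\theta=u_2(0)/u_1(0)$ and $\kappa=-a_1/a_2$. Lemma~\ref{lem:zeros} gives \eqref{eq:goal}. This completes the proof of Theorem~\ref{thm:degenerate}. \qed

\section{From height bounds to finiteness}\label{sec:count}

\subsection{Counting}

We use the theorem of Pila and Wilkie \cite{PW06} in the following form. Let $Z\subset\PP^n(\R)$ be definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, and suppose that $Z$ contains no semialgebraic arc. Then for every $\epsilon>0$, the set $Z$ has $O_\epsilon(T^\epsilon)$ rational points of multiplicative height at most $T$.

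\begin{prop}\label{prop:count}
Let $\Sigma'\subset\Sigma$ be stable under $\Gal(\Qbar/K)$. If $h(t)\ll d(t)^c$ on $\Sigma'$, then $\Sigma'$ is finite.
\end{prop}
\begin{proof}
Cover $S(\C)$ by finitely many relatively compact coordinate discs and finitely many small sectors at the punctures. Let $U$ be one of these sets, and trivialize $\HH_1$ on it. The period vector $u\colon U\to\C^4$ of $\omega$ is definable, by \eqref{eq:expansion}.

For $t\in U$, the kernel of $\gamma\mapsto\int_\gamma\omega_t$ on $\HH_1(A_t,\R)=\R^4$ is a symplectic plane. Let $\iota(t)$ be the involution that is $-1$ on this plane and $+1$ on its orthogonal complement. The image $Z$ of the map $t\mapsto[\iota(t)]\in\PP(\End\R^4)$ is definable. On a fiber of this map, $\omega_t$ kills one of two fixed planes. So the fibers are discrete by Lemma~\ref{lem:indep}. By o-minimality they are finite, of bounded cardinality.

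The set $Z$ contains no semialgebraic arc. Suppose that it does, and let $\Gamma$ be the complex Zariski closure of the arc, which is a curve. Consider the points of $\Gamma$ represented by involutions of trace zero. The two eigenspaces of such an involution, acting on row vectors, define two lines in $\PP^3(\C)$. The union of all these lines is a constructible set of dimension at most $2$, so it lies in a hypersurface. Since $u(t)\iota(t)=u(t)$, this hypersurface contains $[u(t)]$ for uncountably many $t\in U$, and hence for all $t\in U$. This contradicts Lemma~\ref{lem:indep}.

Now let $t\in\Sigma'\cap U$. Then $\iota(t)=\lambda/\delta$, so $[\iota(t)]=[\lambda]$ is a rational point of $Z$. We have $D\ll d^c$ by \eqref{eq:MW}. On a sector, \eqref{eq:local} gives $m\ll d\,h(t)\ll d^c$. On a disc, the Hodge metric is bounded above and below. So by \eqref{eq:entries} the point $[\lambda]$ has multiplicative height $\ll d^c$.

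The $d$ conjugates of $t$ thus give $\gg d$ rational points of height $\ll d^c$ on one of the finitely many sets $Z$. By the Pila--Wilkie theorem, $d$ is bounded on $\Sigma'$. Then $D$ is bounded, and $\Sigma'$ is finite.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
In case (1) we apply Theorem~\ref{thm:degenerate}. If (1) fails and (2) holds, we apply Proposition~\ref{prop:ample}. Either way $h(t)\ll(\log 2D)^c$ on $\Sigma$. Together with \eqref{eq:MW} this gives $h(t)\ll(\log 2d)^c$. So $\Sigma$ is finite by Proposition~\ref{prop:count}. The other eigenform points are finite in number by Theorem~\ref{thm:ZP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every Veech surface of genus $2$ is an eigenform \cite{McM03}. So Theorem~\ref{thm:eigen} gives the result if the Jacobian degenerates. It also gives the result if $\deg\cL<0$: the Hodge bundle $\Omega$ is nef, so $\Omega\otimes\cL^{-1}$ is then ample.

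By Proposition~\ref{prop:dichotomy}, we may now assume that $\cG$ is abelian over $\Sbar$, that the family lies in $\cH(1,1)$, and that $\xi(P)=0$ for some $P$. By Theorem~\ref{thm:ZP} we need only consider Veech surfaces with $t\in\Sigma$. By \cite{McM06} and \cite{GJ00}, such a surface either lies in the orbit of the regular decagon or covers an elliptic curve with branching over torsion points. The orbit of the decagon lies over one Humbert surface, so it accounts for finitely many $t$.

In the other case, the kernel of $\omega_t$ on $\HH_1(A_t,\R)$ is a rational subspace, so $\delta\in\Z$. Let $l\in\Lie A_t$ be a logarithm of $\xi(t)$. Then $\omega_t(l)$ is a relative period of $\omega_t$, so it equals $\omega_t(\gamma)$ for some $\gamma\in\HH_1(A_t,\Q)$. The endomorphism $\lambda+\delta$ kills $\ker\omega_t$, so $(\lambda+\delta)l=(\lambda+\delta)\gamma$. Thus $(\lambda+\delta)\xi(t)$ is torsion, and $t\in\Sigma_\xi$. This set is finite by Propositions~\ref{prop:torsion} and~\ref{prop:count}.
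\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:M2}]
A finite cover of a dense open subset of the curve carries a family with six Weierstrass sections. Its Jacobian is Hodge generic, since every principally polarized abelian surface with extra endomorphisms lies on a Humbert surface. Apply Theorem~\ref{thm:main} to the six forms with a double zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periods}]
Every orbit in $\cH(2)$ is either dense or that of a Veech surface \cite{McM07}. So (1) follows from Theorem~\ref{thm:main}.

For (2), note that the family satisfies one of the conditions of Theorem~\ref{thm:eigen}, by Proposition~\ref{prop:dichotomy}. Discard the eigenform points and the points where $\End(A_t)$ has rank greater than $2$. For any other algebraic $t$, the algebra $\mathcal E=\End(A_t)\otimes\Qbar$ is $\Qbar$ or $\Qbar\times\Qbar$, and no nonzero element of it kills $\omega_t$. By W\"ustholz's theorem on linear relations between periods \cite{HW22}, integration defines an injective map
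\begin{displaymath}
\HH_1(A_t,\Qbar)\otimes_{\mathcal E}\HH^1_\dR(A_t/\Qbar)\longrightarrow\C.
\end{displaymath}
For $\gamma\neq0$ the element $\gamma\otimes\omega_t$ is nonzero. Hence $\int_\gamma\omega_t\neq0$.
\end{proof}

\section{An example}\label{sec:example}

Let $S=\PP^1\setminus\{0,1,3,7,\infty\}$, and take
\begin{displaymath}
X_t\colon\ y^2=z(z-1)(z-3)(z-7)(z-t),\qquad \omega=dz/y.
\end{displaymath}
The monodromy group is Zariski dense in $\Sp_4$ \cite[Thm.~10.1.16]{KS99}, so the Jacobian is Hodge generic.

Each of the five degenerate fibers has toric rank $1$. At $t=0,1,3,7,\infty$ the elliptic quotients have Legendre parameters
\begin{displaymath}
3,\qquad 7/3,\qquad 7,\qquad 3,\qquad 9/7,
\end{displaymath}
respectively. Each of them has potentially multiplicative reduction at $3$ or at $7$. So every boundary point has a place with $r=1$ and $r_v=2$, and our proof needs Proposition~\ref{prop:padic} whichever point is chosen.

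By Theorem~\ref{thm:main}, only finitely many $(X_t,dz/y)$ are Veech surfaces. All the others have dense orbit in $\cH(2)$. For all but finitely many real algebraic $t>7$, the four numbers
\begin{displaymath}
\int_0^1\frac{dz}{|y|},\qquad\int_1^3\frac{dz}{|y|},\qquad\int_3^7\frac{dz}{|y|},\qquad\int_7^t\frac{dz}{|y|}
\end{displaymath}
are linearly independent over $\Qbar$.

\end{document}
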